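# Arnold–Liouville with singularities for the focusing nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the focusing nonlinear Schrödinger equation on the circle near every isospectral set in $L^2$, degenerate or not. A neighborhood of such a set carries a Hamiltonian torus action of finite corank. With its foliation, it is real analytically isomorphic to a direct product of an infinite-dimensional oscillator, a torus, and finitely many explicit polynomial singularities which depend only on the multiplicities of the eigenvalues. It also has canonical coordinates, which are Birkhoff coordinates outside a finite-dimensional symplectic factor. A full system of Birkhoff coordinates exists if and only if all non-real eigenvalues are simple and all real ones are double.

## 1. Introduction

Near a compact regular level set, an integrable Hamiltonian system is a trivial family of tori with action-angle coordinates. Zung [Z1] determined what survives near a nondegenerate singular level set satisfying a stability condition. There is still a torus action and a partial system of action-angle coordinates. Moreover, a finite covering of the foliation is homeomorphic to a product of a regular factor with elliptic, hyperbolic and focus-focus singularities. He expected similar statements to hold for integrable PDE's.

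For the defocusing nonlinear Schrödinger equation all singularities are elliptic, and there are global Birkhoff coordinates [GK]. Things are different for the focusing equation
$$iu_t+u_{xx}+2|u|^2u=0,\qquad x\in\mathbf R/\mathbf Z .$$
Its moment map, which it shares with the whole focusing hierarchy, is the discriminant $\Delta$ of the Zakharov–Shabat operator. This operator is not self-adjoint. Its eigenvalues collide, on and off the real axis, and the level sets of $\Delta$ become singular. So we ask: what does the foliation of $L^2$ by isospectral sets look like near an arbitrary one of them?

Several parts of the answer are known. First, Ercolani and McLaughlin [EM] and Li and McLaughlin [LM] studied the unstable tori and homoclinic orbits attached to non-real double eigenvalues. Second, Schmidt [S] described individual isospectral sets of smooth potentials as finite unions of abelian groups. Third, Birkhoff coordinates were constructed near $u=0$ by Kappeler, Lohrmann, Topalov and Zung [KLTZ], and near potentials all of whose eigenvalues are simple by Kappeler and Topalov [KT1]. The last two authors also showed that gauge invariant Birkhoff coordinates do not exist near certain constant potentials [KT2].

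For the remaining potentials, Zung's survey [Z2] outlines the following picture, without proofs. There should be a torus action of finite corank and partial Birkhoff coordinates. In the nondegenerate case, the foliation should be homeomorphic to the product of an oscillator and finitely many focus-focus singularities. We know of no proof of these statements, and of no proposed description in the degenerate case.

In this paper we answer the question for every $u\in L^2$. Group the eigenvalues into *blocks*, a block being a real eigenvalue or a conjugate pair. We show that each block gives a Hamiltonian circle action near the level set (Theorem 5.1). Our main result is that the foliation is a direct product with one standard factor for each block, depending only on its multiplicity and on whether it is real (Theorem 6.1). Finally, all simple pairs and all real double eigenvalues can be split off symplectically (Theorem 7.1). This tells exactly where Birkhoff coordinates exist (Corollary 7.2).

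The decomposition is stronger than its finite-dimensional prototype. It needs neither nondegeneracy nor a covering, and it is real analytic. For general nondegenerate systems even a smooth decomposition can fail [BI].

The idea is to forget the periodicity constraint on the spectral curve. The eigenvalues can then be moved freely without changing the singularity. We move them close to a configuration whose level set is a single point, and there the inverse function theorem splits the system. Several ingredients are classical: flows defined by factorization [RS], actions as contour integrals [FM], critical values of $\Delta$ as coordinates [MO], and lifts of vector fields tangent to a discriminant [A].

**About the notations.** We put
$$e=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad Q_z=\begin{pmatrix}0&z\\-\bar z&0\end{pmatrix},\qquad f^*(\lambda)=\overline{f(\bar\lambda)} .$$
A scalar function is *real* if $f^*=f$. A matrix function is *real* if it has the form $\left(\begin{smallmatrix}a&b\\-b^*&a^*\end{smallmatrix}\right)$. On the real axis such a matrix is a quaternion, and its determinant is its squared length. $PW[a,b]$ is the space of functions $\int_a^b\hat f(s)e^{i\lambda s}ds$ with $\hat f\in L^2$, and $PW=PW[-1,1]$. The phase space is $L^2=L^2(\mathbf R/\mathbf Z,\mathbf C)$ with $\omega(u,v)=\operatorname{Im}\int\bar uv$. Analytic means real analytic in the sense of Banach spaces. We write $D_n=\{|\lambda-n\pi|<\pi/4\}$.

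**Organization of the paper.** Section 2 is about the monodromy matrix, and Section 3 about the foliation. Section 4 introduces the standard factors. The main results are in Sections 5, 6 and 7. The last section contains an example.

## 2. The monodromy matrix

For $u\in L^2$ let $F(x,\lambda)$ solve $F_x=(\lambda e+Q_{u(x)})F$ with $F(0,\lambda)=1$. Put
$$M=F(1,\cdot),\qquad \Delta=\tfrac12\operatorname{tr}M,\qquad A=M-\Delta,\qquad R=1-\Delta^2 .$$
The matrix $M$ is real with determinant 1. Hence $A$ is real and traceless, and $\det A=R$. The zeros of $R$ are the periodic and antiperiodic *eigenvalues*. They are symmetric under conjugation, and $R\ge0$ on the real axis.

**Theorem 2.1** ([GK]; see [KT1, Section 2]). *Let $u\in L^2$ and let $N$ be large. For $|n|>N$, the disk $D_n$ contains exactly two eigenvalues $\lambda_n^\pm$ and exactly one zero $\lambda_n^\bullet$ of $\Delta'$, which is real. There are $4N+2$ other eigenvalues $\lambda_n^\pm$, $|n|\le N$, all in the disk $|\lambda|<(N+\frac12)\pi$. The sequences $\lambda_n^\pm-n\pi$ and $\lambda_n^\bullet-n\pi$ are in $\ell^2$, and*
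$$R(\lambda)=\sin^2\lambda\;\prod_n\frac{(\lambda-\lambda_n^+)(\lambda-\lambda_n^-)}{(\lambda-n\pi)^2}.$$

Let $\mathcal M$ be the set of real matrix functions $M$ with $\det M=1$ such that the entries of $M-\exp(\lambda e)$ are in $PW$. Descriptions of monodromy matrices in such terms go back to Tkachenko [T]. Since we need analyticity, we give a proof, by layer stripping (cf. [TT]).

**Proposition 2.2.** *The map $u\mapsto M$ is an analytic bijection from $L^2$ onto $\mathcal M$. Locally, its inverse extends analytically to the ambient affine space.*

*Proof.* For a potential $u$ on $[0,l]$ write
$$\exp(-\lambda le)F(l,\lambda)=\Gamma=\begin{pmatrix}\alpha^*&-\beta^*\\ \beta&\alpha\end{pmatrix}.$$
The Picard series shows that $\alpha-1$ and $\beta$ lie in $PW[0,2l]$ and depend analytically on $u$. For $l=1$ this gives $M\in\mathcal M$. When $\|u\|_{L^1}$ is small, the series also gives
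$$\|\hat\beta(2x)+\tfrac12\bar u(x)\|_{L^2}=O(\|u\|_{L^1}^2\|u\|_{L^2}),\qquad \|\widehat{\alpha-1}\|_{L^1}=O(\|u\|_{L^1}^2),$$
with the corresponding bounds for the differentials.

Conversely, let $\alpha-1,\beta\in PW[0,2l]$, with $\det\Gamma=1$ and $\|\Gamma-1\|_{L^2(\mathbf R)}\le m$. We look for a potential on $[0,h]$, with matrix $\Gamma_0$, such that the entry $\beta_1=\beta\alpha_0-\alpha\beta_0$ of $\Gamma_1=\Gamma\Gamma_0^{-1}$ has no Fourier spectrum in $[0,2h]$. Only the restriction of $\widehat{\alpha-1}$ to $[0,2h]$ enters this condition, and its $L^1$ norm is $O(m\sqrt h)$. Also $\|u\|_{L^1}\le\sqrt h\|u\|_{L^2}$. So the condition is a fixed point equation $\bar u(x)=-2\hat\beta(2x)+\cdots$. It is contracting on any large ball of $L^2(0,h)$, provided $h$ is small in terms of $m$ and the radius. The solution depends analytically on $(\alpha,\beta)$, whether or not $\det\Gamma=1$.

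We claim that $\alpha_1-1\in PW[0,2l-2h]$ and $\beta_1\in PW[2h,2l]$. The identity $\alpha_1\alpha_0=\alpha+\beta_1\beta_0^*$, with $1/\alpha_0$ expanded in a Neumann series, shows that $\alpha_1-1$ has spectrum in $[0,\infty)$. Thus $\alpha^*,\alpha_1^*\to1$ as $\operatorname{Im}\lambda\to-\infty$. The identities
$$\beta_1\alpha^*=\alpha_1^*\beta-\beta_0,\qquad \alpha_1\alpha_1^*=1-\beta_1\beta_1^*$$
now give in this limit first $\beta_1=O(e^{2l|\operatorname{Im}\lambda|})$, and then $\alpha_1=O(e^{(2l-2h)|\operatorname{Im}\lambda|})$. The Paley–Wiener theorem proves the claim.

Next, $\|\Gamma-1\|^2=\int_{\mathbf R}(2-\alpha-\alpha^*)$. The function $\alpha-1$ differs from $(\alpha_1-1)+(\alpha_0-1)$ by a sum of products of two Hardy class functions, and such products have integral zero. Hence $\|\Gamma_1-1\|\le m$. We can therefore repeat the step for $(\alpha_1,e^{-2i\lambda h}\beta_1)$ with the same $h$. Finitely many steps give $u$ and its uniqueness. Inserting at each step the orthogonal projections onto the required spaces $PW[a,b]$, we get the analytic extension. ∎

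The next computation is standard (cf. [FT]). For $\mu\in\mathbf C$ put $W=F(x,\mu)A(\mu)F(x,\mu)^{-1}$. The matrix $Y_\mu=[W,e]$ is off-diagonal, and we regard it as a complexified variation of $Q_u$.

**Lemma 2.3.** *We have $\iota_{Y_\mu}\omega=-2\,d\Delta(\mu)$. The derivative of $M(\lambda)$ along $Y_\mu$ is $[A(\mu),A(\lambda)]/(\lambda-\mu)$.*

*Proof.* The first formula follows from $d\Delta(\mu)(v)=\frac12\int\operatorname{tr}(WQ_v)$ and $\omega(u,v)=-\frac12\int\operatorname{tr}(eQ_uQ_v)$. The matrix $Z=W/(\lambda-\mu)$ satisfies $Z_x-[\lambda e+Q_u,Z]=Y_\mu$. So the variation of $F$ is $ZF-FZ(0)$. Since $Z(1)=Z(0)$, the second formula follows. ∎

## 3. The singular foliation

**Definition 3.1.** A *block of degree $m$* is either a conjugate pair of non-real eigenvalues of multiplicity $m$, or a real eigenvalue of multiplicity $2m$. Blocks of degree 1 are *ordinary*, and the others are *exceptional*.

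By Theorem 2.1, there are only finitely many exceptional blocks.

**Definition 3.2.** The *singularity at $u_0$* is the germ, along the level set $X$ of $\Delta$ through $u_0$, of the partition into level sets. A set is *saturated* if it is a union of level sets. Two singularities are *isomorphic* if an analytic diffeomorphism between saturated neighborhoods maps level sets onto level sets.

We will work in a larger space. Let $\mathcal A$ be the affine Hilbert space of real traceless matrix functions $A$ such that the entries of $A-e\sin\lambda$ are in $PW$. It is foliated by the level sets of $R=\det A$. By Proposition 2.2,
$$L^2\cong\{(\Delta,A):\ \Delta\in\cos\lambda+PW\text{ real},\ A\in\mathcal A,\ \det A=1-\Delta^2\}.\tag{3.1}$$

**Lemma 3.3.** *If the sequences $(\det A_j(k\pi))_{k\in\mathbf Z}$ converge in $\ell^1$ as $j\to\infty$, then $A_j$ has a convergent subsequence in $\mathcal A$. Level sets in $\mathcal A$ and in $L^2$ are compact, and every neighborhood of a level set contains a saturated one.*

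*Proof.* By the sampling theorem, $A\mapsto(A(k\pi))_k$ identifies $\mathcal A$ with $\ell^2(su(2))$. Since $|A(k\pi)|^2=R(k\pi)$, the first statement and the compactness follow. For the last statement, consider the saturated open sets on which $(R(k\pi))_k$ is close to its given value in $\ell^1$ and $R$ is close to its given value on the unit disk. In $L^2$, require also that $\Delta$ be close in $PW$. By the first statement these sets form a basis of neighborhoods. ∎

A *system of cells* is a family of smoothly bounded Jordan domains $D$, symmetric about $\mathbf R$ and with disjoint closures, which differs from the family $(D_n)$ in finitely many members. It comes with a *reference function* $S$. This is an entire function whose zeros are real and lie in the cells, and such that $S/\sin\lambda$ is rational and equal to 1 at infinity. Let $S_D$ be the monic polynomial formed by the zeros of $S$ in $D$, and let $d_D$ be its degree.

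We call $R$ *adapted* if it has exactly $2d_D$ zeros in each cell and no others. Suppose that $R=\det A$ with $A\in\mathcal A$, or that $R=1-\Delta^2$ with $\Delta\in\cos\lambda+PW$. On the exterior of the cells, $R/S^2$ tends to 1 at infinity and depends continuously, in the supremum norm, on $A$ or $\Delta$. So being adapted is an open condition. By Liouville's theorem, an adapted $R$ is determined by its zeros.

Let $\Sigma=\bigcup\partial D$, and let $\mathcal B$ be the Sobolev space $H^1(\Sigma)$. It is a Banach algebra. We use three subalgebras:

- $\mathcal B^+$ consists of the functions which extend holomorphically into each cell.
- $\mathcal B^-$ consists of the families $(f_D)$ such that each $f_D$ extends holomorphically to the complement of its own cell and vanishes at infinity.
- $\mathcal B^\infty$ consists of the functions which extend holomorphically to the exterior of all cells and tend to 0 at infinity.

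**Lemma 3.4.** *a) $\mathcal B=\mathcal B^+\oplus\mathcal B^-=\mathcal B^+\oplus\mathcal B^\infty$, with bounded projections. The projection $\Pi$ onto $\mathcal B^\infty$ maps $\mathcal B^-$ isomorphically onto $\mathcal B^\infty$.*

*b) The map $A\mapsto L=A/S$ identifies $\mathcal A$ with the set of real $L\in e+sl_2(\mathcal B^\infty)$ such that $SL$ extends holomorphically into the cells.*

*c) Each scalar or matrix $G$ close to 1 in $1+\mathcal B$ factors as $G=H\,\Theta(G)$, with $H\in1+\mathcal B^+$ and $\Theta(G)\in1+\mathcal B^\infty$ close to 1. The factors are unique and holomorphic in $G$, and they are real if $G$ is real.*

*Proof.* The first splitting is Plemelj's theorem on each curve. For $f\in\mathcal B^-$ consider the sum $\sum_Df_D$. On $\partial D_m$, the function $f_{D_n}$ equals $c_n/(m-n)$ up to $O(\|f_{D_n}\|/(m-n)^2)$ in the $C^1$ norm, where $c_n=O(\|f_{D_n}\|)$. The inequalities of Hilbert and Young show that the sum is a bounded operator from $\mathcal B^-$ to $\mathcal B^\infty$. The finitely many other cells need only the Cauchy–Schwarz inequality. The sum differs from $f$ by an element of $\mathcal B^+$, and $\mathcal B^+\cap\mathcal B^\infty=0$ by Liouville's theorem. This proves a).

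Assertion b) follows from a) and the sampling formula $f/\sin\lambda=\sum(-1)^kf(k\pi)/(\lambda-k\pi)$ for $f\in PW$. Assertion c) follows from a) by the inverse function theorem. ∎

## 4. The simplest singularities

Let $\mathcal P_m$ be the space of polynomials $P=e\lambda^m+P_{m-1}\lambda^{m-1}+\dots+P_0$ with $P_k\in su(2)$. The map $P\mapsto\det P$ to real polynomials of degree $2m$ is proper. The circle acts on $\mathcal P_m$ by $P\mapsto\exp(-\theta e)P\exp(\theta e)$. For example, $\mathcal P_1$ consists of the matrices $(\lambda-\tau)e+Q_z$, with determinant $(\lambda-\tau)^2+|z|^2$, and the circle multiplies $z$ by $e^{-2i\theta}$.

When a zero of multiplicity $k$ is perturbed, it splits into the roots of a polynomial
$$(\lambda-\tau)^k+\sigma_{k-2}(\lambda-\tau)^{k-2}+\dots+\sigma_0 .$$
We call $\tau$ the *center* and $\sigma$ the *shape* of this cluster.

**Definition 4.1.** The singularity $\mathcal E_m$ is the set of $P\in\mathcal P_m$ such that $\det P$ is close to $\lambda^{2m}$ and its roots have center 0. The singularity $\mathcal F_m$ is the set of $P\in\mathcal P_m$ such that $\det P$ is close to $(\lambda^2+1)^m$ and its upper roots have center $i$. Both are foliated by the level sets of the shape, which takes values in $\mathbf R^{2m-1}$ and in $\mathbf C^{m-1}$ respectively.

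The substitutions $P\mapsto a^{-m}P(a\lambda+b)$, with $a>0$ and $b\in\mathbf R$, commute with the circle action and move the centers arbitrarily. So $\mathcal E_m$ and $\mathcal F_m$ are analytic manifolds, of dimensions $3m-1$ and $3m-2$. Near the level set of $(\lambda-b)^{2m}$, or of $((\lambda-b)^2+a^2)^m$, the space $\mathcal P_m$ is the product of $\mathcal E_m$, or $\mathcal F_m$, with the space of centers.

**Proposition 4.2.** *a) $\mathcal E_1$ is the elliptic singularity, and $\mathcal F_1$ is a circle.*

*b) $\mathcal F_2$ is the focus-focus singularity of the spherical pendulum. Its central level set is a once pinched torus.*

*c) The central level set of $\mathcal E_m$ is a point, and that of $\mathcal F_m$ is connected.*

*Proof.* Assertion a) is clear. For b), with the Euclidean product of $su(2)$,
$$\det P=\lambda^4+2\langle e,P_1\rangle\lambda^3+(|P_1|^2+2\langle e,P_0\rangle)\lambda^2+2\langle P_0,P_1\rangle\lambda+|P_0|^2 .$$
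Near $(\lambda^2+1)^2$, the conditions $|P_0|=1$, $\langle P_0,P_1\rangle=0$ define another slice for the above substitutions. This slice is $TS^2$, and the two remaining coefficients are twice the angular momentum and twice the energy of the pendulum. The level set is that of the upper equilibrium, which is described in [D].

For c), if $|P|^2=\lambda^{2m}$ on $\mathbf R$, then $P=e\lambda^m$. Now let $\det P=(\lambda^2+1)^m$ with $m\ge2$. Then $P(i)$ is nilpotent. Choose a line in $\mathbf C^2$, namely $\ker P(i)$ if $P(i)\ne0$, and an eigenline of $P'(i)$ otherwise. Take a unitary basis whose second vector spans this line. In this basis $P_{11}(i)=0$, and $P_{12}$ vanishes to second order at $i$; in the first case, use $\det P=-P_{11}^2-P_{12}P_{21}$.

Let $q\in su(2)$ be $\operatorname{diag}(i,-i)$ in this basis. Then $(\lambda+q)P(\lambda-q)$ is divisible by $(\lambda^2+1)^2$. So $P=(\lambda-q)\tilde P(\lambda+q)$, where $\tilde P\in\mathcal P_{m-2}$ has determinant $(\lambda^2+1)^{m-2}$. Conversely, every such product with $|q|=1$ lies in the level set. By induction, the level set is a continuous image of a product of two-spheres and at most one circle. ∎

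The last model is the *oscillator* $\mathcal O_\gamma$, for a sequence $\gamma_n\ge0$ in $\ell^2$. It is the germ along the torus $\{|z_n|=\gamma_n\}$ of the space $\ell^2(\mathbf C)$, foliated by the tori $\{|z_n|=\mathrm{const}\}$.

## 5. Torus action

Fix a system of cells and let $\mathbf T=\prod_D\mathbf R/\pi\mathbf Z$, with the product topology. If $R$ is adapted, then $R/S^2$ has winding number zero on each $\partial D$. We define $\sqrt R$ on $\Sigma$ by requiring that $\sqrt R/S$ be positive at real points.

If $R=1-\Delta^2$, then $\Delta+i\sqrt R$ is inverted by the operation $*$, which preserves winding numbers. So it equals $e^{ip}$ with $p$ real and single-valued on each $\partial D$. We put
$$J_D=\frac1{2\pi i}\oint_{\partial D}p\,d\lambda .$$

**Theorem 5.1.** *Let $A_0\in\mathcal A$ have adapted determinant. Then $\mathbf T$ acts continuously on a saturated neighborhood of the level set of $A_0$, preserving $R$, with the following properties.*

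*a) The maps $A\mapsto\theta\cdot A$ extend to a fixed complex neighborhood of the level set. There they are holomorphic, uniformly bounded, and continuous in $\theta$.*

*b) The circle of the cell $D$ is generated by*
$$\xi_D(A)(\lambda)=\frac1{2\pi i}\oint_{\partial D}\frac{[A(\mu),A(\lambda)]}{(\lambda-\mu)\sqrt{R(\mu)}}\,d\mu .$$
*In particular, a small deformation of finitely many cells and zeros of $S$ does not change the action.*

*c) If $A_0$ comes from a potential, then the action induced on $L^2$ by (3.1) is Hamiltonian, with $\iota_{\xi_D}\omega=2\,dJ_D$.*

*Proof.* The matrix $K=A/\sqrt R$ is real, $K^2=-1$, and $K-e\in sl_2(\mathcal B)$. Regard $\theta$ as a locally constant function on $\Sigma$. We define $\theta\cdot A=gAg^{-1}$ whenever
$$\exp(\theta K)=Hg,\tag{5.1}$$
with $g$ invertible in $1+\mathcal B^\infty$, and $H$ holomorphic and invertible in each cell.

Since $\mathcal B^+\cap\mathcal B^\infty=0$, such a factorization is unique, and hence real. Adding $\pi$ to $\theta_D$ only changes the sign of $H$ in $D$. We have $gAg^{-1}=H^{-1}AH$, so this matrix belongs to $\mathcal A$ by Lemma 3.4 b). If moreover $\exp(\theta'gKg^{-1})=H'g'$, then $\exp((\theta+\theta')K)=HH'g'g$. Thus the group law holds, and (5.1) is solvable for $\theta+\theta'$.

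To solve (5.1), write
$$\exp(\theta K)=\exp(\theta e)\big(1+\exp(-\theta e)\sin\theta\,(K-e)\big).$$
The first factor is constant on each cell. The level set is compact, so the tails of $K-e$ in $\mathcal B$ are uniformly small near it. Hence the second factor is close to 1 as soon as a certain finite set of the $\theta_D$ are small. It is continuous in $\theta$ by dominated convergence. So Lemma 3.4 c) solves (5.1), with the bounds required in a), for $\theta$ in a neighborhood of $0\in\mathbf T$. As $\mathbf T$ is compact and connected, it is a finite sum of such neighborhoods. This gives the action and a).

Differentiating (5.1) in $\theta_D$ at zero gives $\dot g=\Pi(1_{\partial D}K)$, which is the Cauchy integral of $K$ over $\partial D$. This proves the formula in b). The last claim of b) follows because finitely supported $\theta$ are dense in $\mathbf T$.

By Lemma 2.3, $\xi_D$ corresponds to the vector field $\frac1{2\pi i}\oint Y_\mu\,d\mu/\sqrt{R(\mu)}$ on $L^2$. Variations of $\Delta$ and $p$ satisfy $\dot\Delta=-\sqrt R\,\dot p$, and c) follows. ∎

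## 6. Analytic decomposition

**Theorem 6.1.** *Let $u_0\in L^2$. Let $m_1,\dots,m_a$ be the degrees of its non-real exceptional blocks, and $n_1,\dots,n_b$ those of its real exceptional blocks. Put*
$$\delta=\sum(m_i-2)+\sum(n_j-1).$$
*Then $u_0$ has at least $\delta$ pairs of simple eigenvalues, and the singularity at $u_0$ is isomorphic to*
$$\mathcal F_{m_1}\times\dots\times\mathcal F_{m_a}\times\mathcal E_{n_1}\times\dots\times\mathcal E_{n_b}\times(\mathcal F_1)^\delta\times\mathcal O_\gamma .$$
*Here $\gamma$ is indexed by the ordinary blocks, with $\delta$ simple pairs omitted, and $\gamma_n$ is the distance from the block to the real axis.*

*Moreover, there is a system of cells, each containing exactly one block, for which the isomorphism takes the Hamiltonian action of $\mathbf T$ to the product of the standard circle actions.*

Proposition 4.2 gives at once:

**Corollary 6.2.** *i) Every isospectral set is connected.*

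*ii) If all eigenvalues of $u_0$ are at most double, then the singularity at $u_0$ is isomorphic to the direct product of an oscillator and of one focus-focus singularity for each pair of non-real double eigenvalues.*

The proof uses three lemmas. The first one splits $\mathcal A$ near the point $eS$. Let $\mathcal X$ be the affine Hilbert space of families $(P_D)$, with $P_D\in\mathcal P_{d_D}$ and $\sum\|P_D-eS_D\|^2<\infty$. It is foliated by $(\det P_D)$, and $\mathbf T$ acts on it factor by factor.

**Lemma 6.3.** *The point $eS$ is a level set in $\mathcal A$. There is a $\mathbf T$-equivariant analytic diffeomorphism between saturated neighborhoods of $eS$ in $\mathcal A$ and of $(eS_D)$ in $\mathcal X$. Under it, the roots of $\det P_D$ are the zeros of $\det A$ in $D$.*

*Proof.* If $|A|^2=S^2$ on $\mathbf R$, then $A/S$ is entire. So $A=eS$ by Lemma 3.4.

For $L^-\in e+sl_2(\mathcal B^-)$ close to $e$, put
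$$s=\sqrt{\det L^-},\qquad \psi=\tfrac12\big(1-s^{-1}L^-e\big).$$
These lie in $1+\mathcal B^-$, and $L^-=s\,\psi e\psi^{-1}$. Factor $s=c\,\Theta(s)$ and $\psi=H\,\Theta(\psi)$ as in Lemma 3.4 c). Define
$$L=\Theta(s)\,\Theta(\psi)\,e\,\Theta(\psi)^{-1}\in e+sl_2(\mathcal B^\infty).$$
Then
$$L^-=c\,HLH^{-1},\qquad c,H\in1+\mathcal B^+ .\tag{6.1}$$
The map $L^-\mapsto L$ is holomorphic and commutes with the real structures. By (6.1), its differential at $e$ is $\Pi$. So it is locally invertible, by Lemma 3.4 a).

By (6.1) again, $SL$ extends holomorphically into the cells if and only if $SL^-$ does. For real matrices, the first condition means $SL\in\mathcal A$. The second means that $L^-=P_D/S_D$ on each $\partial D$, with $(P_D)\in\mathcal X$. So we get a local diffeomorphism between $\mathcal X$ and $\mathcal A$. The determinant of (6.1) gives the statement on zeros. Both base points are level sets with arbitrarily small saturated neighborhoods, so we can restrict to such neighborhoods.

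The action of $\theta$ on $\mathcal X$ fixes $s$ and replaces $\psi$ by $\psi^\theta=\exp(-\theta e)\psi\exp(\theta e)$. Hence $\Theta(\psi)\exp(\theta e)=\tilde H\,\Theta(\psi^\theta)$, with $\tilde H$ holomorphic and invertible in the cells. Since $K=\Theta(\psi)e\Theta(\psi)^{-1}$, this is (5.1) with $g=\Theta(\psi^\theta)\Theta(\psi)^{-1}$. Equivariance follows. ∎

The second lemma moves the eigenvalues. Let $R_0=\det A_0$, and take a finite, conjugation invariant set of its distinct zeros $\lambda_j$, with multiplicities $k_j$. Let them move along piecewise linear paths $\lambda_j(t)$, $0\le t\le1$. The motion is to be symmetric under conjugation, and the paths must not collide with each other or with the other zeros. Put
$$R_t=R_0\prod_j\Big(\frac{\lambda-\lambda_j(t)}{\lambda-\lambda_j}\Big)^{k_j}.$$
Suppose that $R_t$ is adapted to a system of cells, in which finitely many cells and zeros of $S$ move continuously with $t$.

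**Lemma 6.4.** *There is a $\mathbf T$-equivariant analytic diffeomorphism between saturated neighborhoods of the level sets of $R_0$ and $R_1$ in $\mathcal A$. It translates the zeros of $\det A$ near $\lambda_j$ by $\lambda_j(1)-\lambda_j$, and it fixes all other zeros.*

*Proof.* Let $A$ be close to the level set of $R_t$, and $R=\det A$. Let $f_j$ be the monic polynomial formed by the zeros of $R$ near $\lambda_j(t)$. Let $G_j$ be the sum of the principal parts of $[A,A']/4R$ at these zeros. Both depend analytically on $A$, being given by contour integrals. Define
$$Z_t(A)=-\sum_j\dot\lambda_j(t)\Big(\frac{f_j'}{2f_j}A+[G_j,A]\Big).$$
The formula for the double vector product in $su(2)$ gives
$$A'=\frac{R'}{2R}A+\Big[\frac{[A,A']}{4R},A\Big].$$
So near $\lambda_j(t)$, the $j$-th bracket in $Z_t$ differs from $A'$ by a holomorphic function. Hence $Z_t(A)$ is entire. It is real, and it is obtained from $A$ by multiplication with rational functions vanishing at infinity. Thus its entries are in $PW$, and $Z_t$ is an analytic vector field. Along it,
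$$\dot R=-R\sum_j\dot\lambda_j\,f_j'/f_j .$$
This says that the $j$-th cluster is translated with velocity $\dot\lambda_j$, while the other zeros stay fixed.

Now average $Z_t$ over $\mathbf T$. By Theorem 5.1 b), the action is locally independent of $t$. By Theorem 5.1 a), the average is an analytic vector field. It is invariant, and it gives the same equation for $R$.

The union of the level sets of the $R_t$ is compact by Lemma 3.3. So the flow of the averaged field exists for $0\le t\le1$, in both directions, on these level sets and therefore near them. Its time one map is the required diffeomorphism. ∎

The third lemma concerns the constraint in (3.1). Let $\Delta$ vary in $\cos\lambda+PW$ near the discriminant $\Delta_0$ of $u_0$, and let $N$ be large. We call a block *high* if it lies in some $D_n$ with $|n|>N$, and *low* otherwise. Write $\varphi=(\Delta-\cos\lambda)/\sin\lambda$. On the high circles, the function
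$$R/\sin^2\lambda=1-2\varphi\cot\lambda-\varphi^2$$
is close to 1 in $1+\mathcal B$. Splitting its logarithm along $\mathcal B^+\oplus\mathcal B^-$, we obtain
$$R=w_n(\lambda)\big((\lambda-\tau_n)^2+I_n\big)\quad\text{on }D_n,\qquad |n|>N.$$
The sequences $(\tau_n-n\pi)$ and $(I_n)$ are small analytic functions of $\Delta$ with values in $\ell^2$. The $w_n$ depend analytically on $\Delta$, uniformly in $n$, and are uniformly close to $\sin^2\lambda/(\lambda-n\pi)^2$.

Let $\kappa_n=R(\lambda_n^\bullet)$ be the critical value of $R$ in $D_n$. Let $\sigma$ be the collection of the shapes of the clusters near the low eigenvalues of $u_0$. Let $s$ be the number of low simple pairs of $u_0$.

**Lemma 6.5.** *For $N$ large the following holds near $\Delta_0$.*

*a) The sequences $\kappa_n/I_n$ and $J_{D_n}/I_n$ extend to analytic functions of $\Delta$ with values in $\ell^\infty$, close to $1$ and $\frac12$ respectively.*

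*b) The map $\Delta\mapsto(\sigma,\kappa)$, with $\kappa\in\ell^2$, is a submersion whose kernel has dimension $s-\delta$.*

*Proof.* a) After translation by $n\pi$, both $\kappa_n$ and $J_{D_n}$ are given by fixed holomorphic functions of $(w,\tau,I)$ near $(\sin^2\lambda/\lambda^2,0,0)$. For $J_{D_n}$, use $p=\arcsin\sqrt R$, noting that $|R|<1$ on the disk. Both functions vanish when $I=0$. Their derivatives in $I$ at the base point are $1$ and $\frac12$. This proves a).

b) For a variation $\dot\Delta\in PW$ at $\Delta_0$ we have $\dot\kappa_n=-2\Delta_0(\lambda_n^\bullet)\dot\Delta(\lambda_n^\bullet)$, and $\Delta_0(\lambda_n^\bullet)$ is close to $\pm1$. Moreover,
$$\sum_{|n|>N}|\dot\Delta(\lambda_n^\bullet)-\dot\Delta(n\pi)|^2\le C\|\dot\Delta\|^2\sum_{|n|>N}|\lambda_n^\bullet-n\pi|^2 .$$
The last sum is small for large $N$. By the sampling theorem, $d\kappa$ is therefore onto, with kernel of dimension $2N+1$.

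Let $\lambda_j$ be the distinct low eigenvalues and $k_j$ their multiplicities. The variation of the shape at $\lambda_j$ is equivalent to the class of $\dot R=-2\Delta_0\dot\Delta$ modulo $(\lambda-\lambda_j)^{k_j-1}$. Here $\Delta_0(\lambda_j)=\pm1$, and $\Delta_0'$ vanishes at $\lambda_j$ to order exactly $k_j-1$. Put $f_0=\prod(\lambda-\lambda_j)^{k_j-1}$ and consider
$$\dot\Delta=\Delta_0'\,f/f_0,$$
where $f$ is a real polynomial of degree less than $\deg f_0$. These functions are in $PW$. They vanish at all high $\lambda_n^\bullet$, so they lie in $\ker d\kappa$. They realize all variations of the shapes, because $\Delta_0'/f_0$ does not vanish at the $\lambda_j$.

So $(\sigma,\kappa)$ is a submersion, with kernel of dimension $2N+1-\deg f_0$. The degrees of the low blocks add up to $2N+1$. A non-real block of degree $m$ contributes $2m-2$ to $\deg f_0$, and a real one contributes $2m-1$. Hence the dimension is $s-\delta$. ∎

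*Proof of Theorem 6.1.* Fix $N_1$ as in Theorem 2.1. To each block in the disk $|\lambda|<(N_1+\frac12)\pi$ assign its own real point $x_j$ of this disk, preserving the order of the real blocks. If $d_j$ denotes the degree of the block, put
$$S=\sin\lambda\;\frac{\prod_j(\lambda-x_j)^{d_j}}{\prod_{|k|\le N_1}(\lambda-k\pi)} .$$
As cells take small disks around the $x_j$, together with the $D_n$ for $|n|>N_1$. Fix the neighborhood of $eS$ given by Lemma 6.3.

Now take $N\gg N_1$, and move each low block to the center of its cell if it is real, and very close to this center if it is not. The blocks with $N_1<|n|\le N$ move inside $D_n$. The other low blocks move inside the large disk. Their motion extends to an isotopy of this disk which commutes with conjugation. Pulling back the cells and the points $x_j$ by this isotopy, we get the moving system of cells required in Lemma 6.4. Each cell contains exactly one block.

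By Theorem 2.1, the final function $R_1$ is as close as we like to
$$S^2\prod_{|n|>N}\frac{(\lambda-\lambda_n^+)(\lambda-\lambda_n^-)}{(\lambda-n\pi)^2}.$$
As $N\to\infty$ this function tends to $S^2$ locally uniformly. Its value at $k\pi$ is zero for $N_1<|k|\le N$. For $|k|>N$ it is $O(|\lambda_k^+-k\pi|^2)$ uniformly, since the remaining factors are bounded by the Cauchy–Schwarz inequality. So we can arrange that $R_1(k\pi)\to S^2(k\pi)$ in $\ell^1$. By Lemma 3.3, for $N$ large the level set of $R_1$ lies in the chosen neighborhood of $eS$.

Compose the diffeomorphisms of Lemmas 6.4 and 6.3. By (3.1), a neighborhood of $X$ becomes, equivariantly, a neighborhood of a level set in
$$\{(\Delta,(P_D)):\ \det P_D=r_D(\Delta)\text{ for all }D\}.$$
Here $r_D(\Delta)$ is the monic polynomial formed by the translated zeros of $1-\Delta^2$ in $D$. The identification is given in both directions by restrictions of analytic maps.

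These equations express all centers as analytic functions of $\Delta$, so the centers can be dropped from the coordinates. By Section 4, what remains besides $\Delta$ is the following.

1. For each exceptional block, a point of $\mathcal F_m$ or $\mathcal E_m$ whose shape is prescribed by $\Delta$.
2. For each of the $s$ low simple pairs, an arbitrary angle $\arg z_D$.
3. For each other block, a number $z_n$ with $|z_n|^2=I_n(\Delta)$. For a low real double eigenvalue, $I_n$ denotes its shape, and we put $\kappa_n=I_n$.

The normalization of $\mathcal F_m$ multiplies the components of the shape by positive analytic factors. Since the shapes vanish at $\Delta_0$, this does not affect Lemma 6.5 b).

For the high blocks, multiply $z_n$ by $\sqrt{\kappa_n/I_n}$. By Lemma 6.5 a) this is an analytic change of variables, after which $|z_n|^2=\kappa_n$. By Lemma 6.5 b), we have $s\ge\delta$, and $(\sigma,\kappa)$ can be completed by $s-\delta$ real functions to a coordinate system for $\Delta$. The equations now merely determine $\sigma$ and $\kappa$ from the other coordinates. So the singularity is isomorphic to
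$$\mathcal Y\times\mathbf D^{s-\delta}\times(\mathcal F_1)^s\times\mathcal Z .\tag{6.2}$$
Here $\mathcal Y$ is the product of the exceptional factors, $\mathbf D^{s-\delta}$ is a cube foliated by points, and $\mathcal Z$ is the oscillator with coordinates $z_n$.

Combine the cube with $s-\delta$ of the circles to form annuli, and add these to the oscillator. A diagonal rescaling, bounded together with its inverse, gives the stated radii $\gamma_n$. All steps are equivariant. ∎

## 7. Action-angle coordinates

The isomorphism of Theorem 6.1 is not claimed to be symplectic. However, all ordinary blocks split off symplectically.

**Theorem 7.1.** *Let $u_0\in L^2$, and let $k$ be the sum of the degrees of its exceptional blocks. There is an analytic symplectic manifold $(V,\omega_V)$ of dimension $2k$, and an analytic diffeomorphism $u\mapsto(v,\zeta)$ from a saturated neighborhood of $X$ onto an open subset of $V\times\ell^2(\mathbf C)$, with the following properties. There is one coordinate $\zeta_D$ for each ordinary block, and*
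$$\omega=\omega_V+\frac i2\sum_Dd\zeta_D\wedge d\bar\zeta_D .$$
*The circle of the block $D$ rotates $\zeta_D$ and fixes the other coordinates. The moment map $\Delta$ depends only on $v$ and on the actions $|\zeta_D|^2$.*

**Corollary 7.2.** *The following conditions are equivalent.*

*i) A saturated neighborhood of $X$ has analytic Birkhoff coordinates, that is, canonical coordinates $\zeta\in\ell^2$ in which the level sets of $\Delta$ are the tori $\{|\zeta_n|=\mathrm{const}\}$.*

*ii) All non-real eigenvalues of $u_0$ are simple, and all real ones are double.*

*Proof of Theorem 7.1.* We use the model (6.2), and we adapt the scheme of [Z1, Section 8]. Let $O$ be a small ball in the real space $\ell^1$ around the value $\kappa^0$ of $\kappa$ on $X$. Put
$$\mathcal Q=\mathcal Y\times\mathbf D^{s-\delta}\times O .$$Let $\mathrm{pr}$ be the map from (6.2) to $\mathcal Q$ which forgets the $s$ angles and sends $z$ to $\kappa=(|z_n|^2)$. Then $\Delta$ and the $J_D$ are analytic functions on $\mathcal Q$.

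From now on $D$ runs over the ordinary blocks. Let $\partial_D$ generate the rotation $z_D\mapsto e^{it}z_D$. Then $\partial_D=-\frac12\xi_D$, so $\iota_{\partial_D}\omega=-dJ_D$ by Theorem 5.1.

For the coordinates of $\mathcal Z$ we have $J_n=\eta_n\kappa_n$, where $\eta$ is analytic with values in $\ell^\infty$ and bounded away from zero. For high blocks this is Lemma 6.5 a). For a low real double eigenvalue, shrink the contour to a small circle. The same computation then gives $\partial J/\partial I=\pm\frac12\sqrt{w(\tau)}\ne0$.

If $\eta_n<0$, replace $(z_n,J_n)$ by $(\bar z_n,-J_n)$. Add constants to the other $s$ actions to make them positive. Define $\zeta_n=\sqrt{2\eta_n}\,z_n$ for the coordinates of $\mathcal Z$, and $\zeta_D=\sqrt{2J_D}\,e^{i\arg z_D}$ for the $s$ angles. Then $J_D=\frac12|\zeta_D|^2$ for all $D$.

*Step 1: a form on the quotient.* Restrict $\omega$ to the slice where the $s$ angles vanish and $z$ is real. The restriction is invariant under each reflection $z_n\mapsto-z_n$. So the coefficients of $dz_n$ are odd in $z_n$, those of $dz_n\wedge dz_m$ are odd in $z_n$ and $z_m$, and all other dependence on $z$ is even.

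The slice meets $X$ in a compact set. Hence the coefficients extend holomorphically, with a common bound, to a complex neighborhood of this set of fixed radius. By the Schwarz lemma, on a smaller such neighborhood they remain uniformly bounded after division by $z_n$ or $z_nz_m$.

For complex numbers, $\min_\pm|z\mp\gamma|^2\le|z^2-\gamma^2|$. So if a complex sequence $\kappa$ is close to $\kappa^0$ in $\ell^1$, then all its square roots $z$ lie in this neighborhood. The quotients, being even, are therefore uniformly bounded holomorphic functions of $\kappa\in\ell^1$. Bounded matrices define bounded bilinear forms on $\ell^1$, and $d\kappa_n=2z_ndz_n$. Consequently the restriction of $\omega$ is the pull-back of a closed analytic 2-form $\Omega$ on $\mathcal Q$. We have
$$\omega=\mathrm{pr}^*\Omega+\frac i2\sum d\zeta_D\wedge d\bar\zeta_D .\tag{7.1}$$
Indeed, both sides are invariant, have the same contraction with each $\partial_D$, and agree on the slice. So they agree on the dense set where no $z_n$ vanishes.

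*Step 2: near $\mathrm{pr}(X)$, the map $J=(J_D):\mathcal Q\to\ell^1$ is a submersion with symplectic fibers.* We have $dJ_n=\eta_nd\kappa_n+\kappa_nd\eta_n$. The second term defines a compact operator, because $\kappa\in\ell^1$. So $dJ$ is Fredholm, of index
$$\dim\mathcal Y+(s-\delta)-s=\sum(3m_i-2)+\sum(3n_j-1)-\delta=2k .$$

Suppose that $\sum c_DdJ_D=0$ at $\mathrm{pr}(u)$, with $u\in X$ and $c\in\ell^\infty$. Then $\sum c_D\partial_D=0$ at $u$. So $c_D=0$ whenever $\zeta_D\ne0$. For the remaining indices $dJ_n=\eta_nd\kappa_n$, so these $c_n$ vanish too. Thus $dJ$ is onto.

Now let $y\in\ker dJ$ be $\Omega$-orthogonal to $\ker dJ$. Then $\iota_y\Omega=\sum c_DdJ_D$ with $c\in\ell^\infty$. Lift $y$ to a vector $\tilde y$ at $u$ with $d\zeta(\tilde y)=0$. To do so, keep the $s$ angles fixed and take $dz_n(\tilde y)=-z_n\,d\eta_n(y)/2\eta_n$. By (7.1), $\iota_{\tilde y}\omega=\sum c_DdJ_D$. Hence $\tilde y=-\sum c_D\partial_D$, and $y=0$.

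*Step 3: straightening.* Let $J^0$ be the value of $J$ on $X$. Let $V$ be a small neighborhood of the compact set $\mathrm{pr}(X)$ in the fiber $J=J^0$, and put $\omega_V=\Omega|_V$. The $\Omega$-orthogonal complements of the fibers define an analytic connection. Parallel transport along the segments issuing from $J^0$ identifies a neighborhood of $\mathrm{pr}(X)$ with $V\times O'$, where $O'$ is a ball around $J^0$ in $\ell^1$.

In these coordinates the radial vector field $E$ of $O'$ is horizontal. So $\iota_E\Omega$ vanishes on $TV$. With $h_t(v,J)=(v,J^0+t(J-J^0))$, the homotopy formula gives
$$\Omega=\omega_V+d\chi,\qquad \chi=\int_0^1h_t^*(\iota_E\Omega)\,\frac{dt}t .$$
The form $\chi$ vanishes on $TV$. Hence $\chi=\sum\vartheta_DdJ_D$, where $\vartheta$ is analytic with values in $\ell^\infty$.

Replace $\zeta_D$ by $e^{-i\vartheta_D}\zeta_D$. This absorbs the term $d\chi=\sum d\vartheta_D\wedge dJ_D$ in (7.1), and gives the required form of $\omega$. The new coordinates $(v,\zeta)$ determine analytically the point $(v,J)$ of $\mathcal Q$, and then the old $\zeta$, the $s$ angles and $z$. So they define an analytic diffeomorphism. Finally, $\Delta$ is a function on $\mathcal Q$. We conclude by restricting to a saturated neighborhood of $X$. ∎

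*Proof of Corollary 7.2.* Under ii) we have $k=0$. By Theorem 6.1 the level sets near $X$ are orbits of $\mathbf T$. So Theorem 7.1 gives i).

Suppose instead that there is an exceptional block. Its polynomial $(\lambda^2+1)^m$ or $\lambda^{2m}$ has arbitrarily small deformations $ff^*$, with the same center and with $f$ monic, which have a non-real root of multiplicity exactly two. Write $f=f_1+if_2$ with $f_1,f_2$ real. Then $ff^*=\det(f_1e+f_2Q_1)$, so the corresponding level set of the model is non-empty.

By Theorem 6.1, every saturated neighborhood of $X$ thus contains a potential with a non-real double eigenvalue. Applying the theorem to this potential, we see that its level set has a pinched torus as a direct factor. So its second homotopy group is non-zero. It is not a torus, and i) fails. ∎

## 8. An example: plane waves

Let $u_0\equiv a>0$. Then $\Delta=\cos\sqrt{\lambda^2+a^2}$. The eigenvalues are the simple pair $\pm ia$ and the solutions of $\lambda^2=j^2\pi^2-a^2$, for $j\ge1$.

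If $k\pi<a<(k+1)\pi$, there are $k$ non-real blocks of degree 2, corresponding to the $k$ unstable modes of the plane wave. All real eigenvalues are double. The singularity is
$$(\mathcal F_2)^k\times\mathcal O_\gamma,$$
with exactly one non-zero $\gamma_n$. In particular, the isospectral set is the product of a circle and $k$ pinched tori.

At the threshold $a=k\pi$, the point $\lambda=0$ is an eigenvalue of multiplicity four. This singularity is degenerate, with $\delta=1$, and it is isomorphic to
$$(\mathcal F_2)^{k-1}\times\mathcal E_2\times\mathcal F_1\times\mathcal O_0 .$$
The five-dimensional factor $\mathcal E_2$ contains the transition in which two elliptic degrees of freedom turn into a focus-focus pair.

Our results are stated in the $L^2$ topology. We have not studied the coordinates in higher Sobolev spaces, as is done in [KT1] for simple spectrum. Nor do we treat reductions with an additional symmetry, such as even potentials or the real modified KdV equation, where hyperbolic factors are to be expected.
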